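\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\va}{\varepsilon}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Topology of Toric Gravitational Instantons]
{The Topology of Asymptotically Flat \\ Toric Gravitational Instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the simply connected 4-manifolds that carry an asymptotically flat toric gravitational instanton. They are the complements of a circle in $\CP$, and in $a\CP\#b\CPb$ with $a\leq 2b$ and $b\leq 2a$. Moreover, the Kerr metrics are the only spin examples. The restrictions come from a formula, in terms of Hankel determinants with positive weights, for every toric ALF or ALE instanton. The examples are obtained by moving the punctures of a singular harmonic map according to its conical singularities, and showing that the punctures can neither collide nor scatter.
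\end{abstract}

\maketitle

\section{Introduction}

The Riemannian black hole uniqueness conjecture \cite{Gibbons,Lapedes} predicted that a nonflat asymptotically flat gravitational instanton is a Kerr metric on $S^2\times\R^2$. The conjecture is false \cite{ChenTeo,LiSun}, and this leaves the question of which manifolds do occur. In this paper we answer that question for toric instantons. With one exception, the Euler characteristic $\chi$ and signature $\tau$ satisfy
\begin{equation}\label{geo}
3|\tau|\leq\chi-2,
\end{equation}
and every pair of integers of equal parity that satisfies \eqref{geo} is attained.

By a \textit{toric instanton} we mean a complete, simply connected, Ricci-flat 4-manifold $(M,g)$ with an effective isometric action of $T^2$, and with one end on which, after an equivariant identification, $|\nabla^k(g-g_0)|=O(r^{-1-k})$ for all $k$. Two models $g_0$ will be allowed. The instanton is \textit{ALF} if
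\begin{equation}\label{model}
g_0=dr^2+r^2(d\theta^2+\sin^2\theta\, d\phi^2)+(dt-N\cos\theta\, d\phi)^2,
\end{equation}
where $(\phi,t)\in\R^2/2\pi\Lambda$ for a lattice $\Lambda$ in which the vectors $(1,\pm N)$ are primitive. It is \textit{asymptotically flat} (AF) if in addition $N=0$, so that the model is a quotient of $\R^4$ by a screw motion. The instanton is \textit{ALE} if the model is $\R^4/H$, for a finite subgroup $H$ of the standard torus in $SO(4)$ that acts freely on $S^3$.

The first counterexample to the conjecture was found by Chen and Teo \cite{ChenTeo}, on $\CP$ minus a circle. It is Hermitian \cite{AA}, and the Hermitian toric instantons were classified by Biquard--Gauduchon \cite{BG} and Araneda--Lucietti \cite{AL}. Kunduri and Lucietti \cite{KL} used singular harmonic maps to produce AF metrics with any rod structure, at the cost of possible conical singularities. Li and Sun \cite{LiSun} removed these singularities for a sequence of rod structures with arbitrarily large second Betti number, and Teo \cite{Teo} wrote down the first new member of that sequence. As for obstructions, Nilsson \cite{Nilsson} applied the Hitchin--Thorpe inequality to rod structures. In the AF case it reads $3|\tau|\leq 2\chi$, which is weaker than \eqref{geo} by a factor of two. In our main result, the connected sum with $a=b=0$ is understood to be $S^4$.

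\begin{thm}\label{main}
A smooth 4-manifold carries an asymptotically flat toric instanton if and only if it is diffeomorphic to the complement of an embedded circle in $\CP$, or in
\begin{equation*}
a\CP\#b\CPb\quad\text{ with }\quad a\leq 2b\quad\text{and}\quad b\leq 2a.
\end{equation*}
\end{thm}

The obstruction behind this theorem applies to all three kinds of end.

\begin{thm}\label{second}
Let $(M,g)$ be a toric ALF or ALE instanton which is not hyperk\"ahler. Then every invariant 2-sphere has self-intersection $0$, $1$ or $-1$. In particular, at most $3^{k}$ rod structures occur with $b_2(M)=k$. Furthermore, the following statements hold.
\begin{enumerate}
\item If $M$ is spin, then $g$ is a Kerr metric.
\item If $g$ is ALF and $\partial_t$ generates a free circle action on the end, then $g$ is a Schwarzschild or Taub-bolt metric.
\item If $g$ is ALE, then $5\leq|H|<\chi(M)$, and $H$ is not conjugate in $O(4)$ to a subgroup of $SU(2)$.
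\end{enumerate}
\end{thm}

Thus the original conjecture is true for toric instantons that are spin. Bando, Kasue and Nakajima \cite{BKN} asked whether all simply connected Ricci-flat ALE 4-manifolds are hyperk\"ahler. Theorem \ref{second} confirms this for toric metrics when $M$ is spin, or $H\subset SU(2)$, or $b_2\leq4$; compare \cite{Nakajima}, where the first two hypotheses are made together but no symmetry is assumed. We do not settle that question for all toric metrics. Nor do we decide which individual rod structures occur in every case, since the sufficient conditions of Theorem \ref{balance} are stronger than the necessary ones of Proposition \ref{restrict}. Those sufficient conditions also yield ALF instantons with $N\neq0$ beyond the Hermitian list, see Corollary \ref{alf}.

The existence proof adapts an idea of Han, Khuri, Weinstein and Xiong \cite{HKWX}, who let the angle defects of a singular harmonic map drive the motion of its punctures. Their flow cannot stagnate, by black hole uniqueness \cite{HKWX2}, and so it ends in a collision. Here the alternative is resolved the other way. We show that collisions and scattering are impossible, and obtain a stagnation point, which is a smooth instanton. Rod lengths are also adjusted to remove cone angles in \cite{LiSun}. What allows us to treat general collisions, and to prove \eqref{geo}, is a formula for all the relevant harmonic maps. Determinantal solutions of these equations go back to the Atiyah--Ward ans\"atze \cite{AW,CFYG} and to inverse scattering \cite{BZ}. The first two members of our family are the Gibbons--Hawking metrics \cite{GH} and the Hermitian metrics of Tod \cite{Tod}, which account for the maps of degree at most one \cite{LiSun}. The point here is that positive weights give exactly the nonsingular maps in every degree, so that geometric inequalities reduce to the triangle inequality.

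Section \ref{background} recalls the reduction to harmonic maps. The explicit family is introduced in Section \ref{family}, where we also state that it contains every instanton. Restrictions on rod structures are derived in Section \ref{restrictions}. Collisions are analyzed in Section \ref{collision}, and stagnation points of the flow are found in Section \ref{flow}. Theorems \ref{main} and \ref{second} are proved in Section \ref{proofs}. Section \ref{param} establishes the completeness of the family, and the appendix verifies the field equations.

\section{Background and Set Up}\label{background}

We use the standard reduction of a toric instanton to Weyl--Papapetrou form \cite{HY,KL,LiSun}, which is as follows. Let $(X,Y)$ be linear coordinates on the Lie algebra of $T^2$, let $\Lambda$ be the lattice of $2\pi$-periodic Killing fields, and let $G$ be the quadratic form that gives the squared length of a Killing field. The function $\rho=\sqrt{\det G}$ and its harmonic conjugate $z$ identify the orbit space with the half-plane $\rho\geq0$, and
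\begin{equation}\label{weyl}
g=e^{2\nu}(d\rho^2+dz^2)+G,\qquad G(X,Y)=\frac{\rho}{\im\Phi}\,|X\Phi-Y|^2 ,
\end{equation}
where $\Phi$ takes values in the upper half-plane $\mathbb{H}^2$. With $\zeta=z+i\rho$, a metric of this form is Ricci-flat if and only if
\begin{equation}\label{einstein}
\Phi_{\zeta\bar\zeta}=\frac{\Phi_\zeta-\Phi_{\bar\zeta}}{4i\rho}+\frac{2\Phi_\zeta\Phi_{\bar\zeta}}{\Phi-\bar\Phi},\qquad
2\nu_\zeta=\frac{i}{4\rho}+\frac{i\rho\,\Phi_\zeta\bar\Phi_\zeta}{(\im\Phi)^2}.
\end{equation}
The first equation says that $\Phi$ is an axisymmetric harmonic map $\R^3\setminus\Gamma\to\mathbb{H}^2$, where $\Gamma$ is the $z$-axis.

The fixed points of the action project to \textit{punctures} $z_1<\dots<z_n$, where $n=\chi(M)=b_2(M)+1$. We write $\zeta-z_j=r_je^{i\theta_j}$, and from now on $\zeta=re^{i\theta}$. The punctures divide $\Gamma$ into \textit{rods} $\Gamma_0,\dots,\Gamma_n$, numbered upwards, with lengths $\ell_p$; thus $\ell_0=\ell_n=\infty$. A primitive \textit{rod vector} $\bv_p\in\Lambda$ vanishes over $\Gamma_p$, and $\bv_{j-1},\bv_j$ is a basis of $\Lambda$ for each $j$. Signs are chosen so that $\det(\bv_{j-1},\bv_j)>0$. Then
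\begin{equation}\label{kappa}
\bv_{p-1}+\bv_{p+1}=\kappa_p\bv_p,\qquad 0<p<n,
\end{equation}
and the integer $-\kappa_p$ is the self-intersection of the invariant sphere over $\Gamma_p$. These integers determine the \textit{rod structure}, that is, the sequence $(\bv_p)$ up to automorphisms of $\Lambda$.

\subsection{The degree}
Choose arguments $\vartheta_p$ for the vectors $\bv_p$ with $0<\vartheta_j-\vartheta_{j-1}<\pi$. We normalize the coordinates so that
\begin{equation}\label{normal}
\bv_n=(1,N),\qquad \bv_0=(-1)^d(1,-N),\qquad |\vartheta_n|<\frac\pi2,\qquad\vartheta_0+\vartheta_n=-d\pi,
\end{equation}
for an integer $d$ called the \textit{degree}. In the ALF case, $X$ and $Y$ are the components along $\partial_\phi$ and $\partial_t$. In the ALE case $\bv_0$ and $\bv_n$ are independent, and an orientation preserving change of coordinates achieves \eqref{normal} with $N=1$.

Set $\lambda=1$ in the ALF case and $\lambda=0$ in the ALE case. Then $0\leq d\leq n-1+\lambda$. Reversing the orientation of the torus changes each $\vartheta_j-\vartheta_{j-1}$ to its supplement, and therefore replaces $d$ by $n-1+\lambda-d$. Let $\mathcal{D}$ be the set of all $(\vartheta_0,\dots,\vartheta_n)$ with increments in $(0,\pi)$ that satisfy the last two conditions of \eqref{normal}, together with $\vartheta_n=\pi/4$ if $\lambda=0$. It is a convex open set of dimension $n-1+\lambda$.

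\subsection{Boundary conditions}
Near a point of $\Gamma_p$ and near the puncture $z_j$, smoothness of $g$ implies that $G$ is uniformly comparable to
\begin{equation}\label{axisbc}
\begin{gathered}
\det(\bv_p,\cdot)^2+\rho^2|\cdot|^2,\\
(r_j+z-z_j)\det(\bv_j,\cdot)^2+(r_j-z+z_j)\det(\bv_{j-1},\cdot)^2,
\end{gathered}
\end{equation}
respectively. Comparison with the model end gives, as $r\to\infty$,
\begin{equation}\label{inftybc}
d_{\mathbb{H}^2}(\Phi,i\rho+N\operatorname{sgn}z)\to0\ \text{ if }\lambda=1,\qquad
d_{\mathbb{H}^2}(\Phi,e^{i\theta})\to0\ \text{ if }\lambda=0.
\end{equation}
These conditions depend only on the punctures and on $\vartheta\in\mathcal{D}$. If two harmonic maps satisfy them, then the distance between the maps is subharmonic off $\Gamma$, bounded, and tends to zero at infinity. Since $\Gamma$ has zero capacity, the two maps coincide \cite{Weinstein}.

\section{An Explicit Family of Harmonic Maps}\label{family}

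Fix $\lambda\in\{0,1\}$, a degree $0\leq d\leq n-1+\lambda$, punctures $z_1<\dots<z_n$, and \textit{weights} $w_1,\dots,w_n>0$. For $S\subset\{1,\dots,n\}$ let $\Delta_S$ be the Vandermonde determinant of the points $z_k$, $k\in S$, and put
\begin{equation*}
\Sigma_l(f_k)=\sum_{|S|=l}\Delta_S^2\prod_{k\in S}w_kf_k,\qquad \Sigma_0=1,\qquad\Sigma_{-1}=0.
\end{equation*}
By the Cauchy--Binet formula, $\Sigma_l(f_k)$ is the $l\times l$ Hankel determinant of the measure $\sum w_kf_k\delta_{z_k}$. Define the positive quantities
\begin{equation}\label{PR}
D=\Sigma_d(1),\qquad P=\Sigma_{d+1}(r_k^{-1})+\lambda\Sigma_d(r_k^{-1}),\qquad R=\Sigma_d(r_k)+\lambda\Sigma_{d-1}(r_k).
\end{equation}
Note that $R$ remains positive at the punctures.

Let $\cP_l$ be the space of polynomials in $x$ of degree at most $l$, and let $[x^l]$ extract the coefficient of $x^l$. Consider the symmetric bilinear form on $\cP_d$ given by
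\begin{equation}\label{B}
B(f_1,f_2)=\sum_{j=1}^nw_je^{i\theta_j}f_1(z_j)f_2(z_j)+\lambda\left(i\rho[x^{2d}]-[x^{2d-1}]\right)(f_1f_2),
\end{equation}
and the determinants
\begin{equation*}
C_l=\det\big(B(x^a,x^b)\big)_{0\leq a,b<l},\qquad F(y)=\det\big(B((y-x)x^a,x^b)\big)_{0\leq a,b<d}.
\end{equation*}
Heine's formula for orthogonal polynomials \cite{Szego} states that
\begin{equation}\label{heine}
[x^d]F=C_d,\qquad B(F,f)=C_{d+1}\,[x^d]f\quad\text{ for }f\in\cP_d.
\end{equation}
The next result is proved in the appendix.

\begin{prop}\label{solution}
For $\rho>0$, the functions $\Phi=C_{d+1}/C_d$ and $e^{2\nu}=PR/D^2$ solve \eqref{einstein} with $\im\Phi>0$. Moreover,
\begin{equation}\label{GW}
G(X,Y)=\frac{|C_{d+1}X-C_dY|^2}{PR},\qquad PR=\lambda|C_d|^2+\sum_{j=1}^n\frac{w_j|F(z_j)|^2}{r_j}.
\end{equation}
\end{prop}

On $\Gamma_p$ we have $e^{i\theta_k}=\epsilon_k^p$, where $\epsilon^p_k=1$ for $k\leq p$ and $\epsilon_k^p=-1$ for $k>p$. Thus $B$ and $F$ restrict there to a constant real form $B_p$ and a real polynomial $F_p$, and $G$ annihilates the constant vector
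\begin{equation*}
u_p=D^{-1}(C_d,C_{d+1})\big|_{\Gamma_p}.
\end{equation*}
Set $\delta_j=\det(u_{j-1},u_j)$. We have
\begin{equation}\label{uXY}
X(u_p)=\frac{\Sigma_d(\epsilon^p_k)}{D},\qquad\text{ and }\qquad Y(u_p)=\frac{\Sigma_{d+1}(\epsilon^p_k)}{D}\ \text{ if }\lambda=0,
\end{equation}
as well as
\begin{equation}\label{Fp}
F_p(y)=\Sigma_d\big(\epsilon_k^p(y-z_k)\big)+\lambda\Sigma_{d-1}\big(\epsilon_k^p(y-z_k)\big).
\end{equation}
Hence $F_p(z_j)$ is the same sum as $R(z_j)$, except that the term of a set $S$ receives one minus sign for each of its punctures that lies strictly between $z_j$ and $\Gamma_p$. In particular,
\begin{equation}\label{triangle}
|X(u_p)|\leq1,\qquad |F_p(z_j)|\leq R(z_j),\qquad F_{j-1}(z_j)=F_j(z_j)=R(z_j).
\end{equation}

\begin{lem}\label{rods}
For $p<q$ it holds that
\begin{equation}\label{det}
\det(u_p,u_q)=\frac{2}{D^2}\sum_{p<j\leq q}w_jF_p(z_j)F_q(z_j),\qquad\delta_j=\frac{2w_jR(z_j)^2}{D^2}>0.
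\end{equation}
The polygonal path through $u_0,\dots,u_n$ crosses the line $X=0$ exactly $d$ times. If $\lambda=1$, then on $\Gamma_p$
\begin{equation}\label{key}
1\leq\frac{PR}{D^2}\leq X(u_p)^2+\frac12\sum_{j=1}^n\frac{\delta_j}{r_j}.
\end{equation}
\end{lem}

\begin{proof}
Evaluating $(B_q-B_p)(F_p,F_q)$ by \eqref{heine} and by \eqref{B} gives \eqref{det}.

The determinants $C_l$ are affine in each $e^{i\theta_j}$, so the path is traced out by raising the $\epsilon_j$ from $-1$ to $1$, one after another. Meanwhile the restriction of $B$ to $\cP_{d-1}$ increases from a negative definite to a positive definite form, and its determinant is $DX$. Its kernel never has dimension two or more, for then $C_d=C_{d+1}=0$, whereas the path misses the origin. The path turns strictly counterclockwise, so $X$ changes sign at each of its zeros. Each zero therefore lowers the index by exactly one, and there are $d$ of them.

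Finally, $PR\geq\Sigma_d(r_k^{-1})\Sigma_d(r_k)\geq D^2$ by the Cauchy--Schwarz inequality. The upper bound in \eqref{key} follows from \eqref{GW} and \eqref{triangle}.
\end{proof}

Let $Q_l$ be the monic orthogonal polynomials of the measure $\mu=\sum w_j\delta_{z_j}$, with squared norms
\begin{equation}\label{h}
h_l=\frac{\Sigma_{l+1}(1)}{\Sigma_l(1)}=\min\Big\{\int f^2d\mu\ \Big|\ f\text{ monic of degree }l\Big\},\qquad h_{-1}=\infty.
\end{equation}
The value $\Phi$ is the critical value of $B(f,f)$ among monic $f$ of degree $d$. When all $\theta_j$ are equal to $\theta$, it is computed by expanding $f$ in the $Q_l$. Since $\theta_j=\theta+O(r^{-1}\sin\theta)$, we obtain
\begin{equation}\label{expansion}
\Phi=i\lambda\rho+h_de^{i\theta}-\frac{\lambda e^{-i\theta}}{h_{d-1}}-2\lambda[x^{d-1}]Q_d+O\left(\frac{\sin\theta}{r}\right)
\end{equation}
as $r\to\infty$. We remove the constant term by a shear $Y\mapsto Y+cX$, without a change of notation. This affects neither $X$ nor any determinant of two vectors. If $\lambda=0$ we also scale the weights so that $h_d=1$; such a scaling acts linearly on the $u_p$. Then the $u_p$ satisfy \eqref{normal} with
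\begin{equation}\label{N}
N=h_d-\frac{\lambda}{h_{d-1}},
\end{equation}
and their arguments define a point $\Theta(w)\in\mathcal{D}$.

\begin{lem}\label{regular}
The map $\Phi$ satisfies \eqref{axisbc} and \eqref{inftybc} with $\bv_p=u_p$. On $\Gamma_p$ we have $G(u_p)=\rho^2e^{2\nu}(1+O(\rho^2))$. If $\lambda=1$ and the pairs $u_{j-1},u_j$ are all bases of one lattice $\Lambda$, then \eqref{weyl} defines a toric ALF instanton with torus $\R^2/2\pi\Lambda$.
\end{lem}

\begin{proof}
Changing the sign of $\rho$ conjugates the $C_l$. Hence $G$ and $\nu$ are smooth functions of $(\rho^2,z)$ near a rod. On $\Gamma_p$ we have $G=e^{-2\nu}\det(u_p,\cdot)^2$ by \eqref{GW}. Since $\det G=\rho^2$, the formula for $G(u_p)$ follows. This gives the first part of \eqref{axisbc}, and smoothness across the rod when $u_p$ has period $2\pi$.

Near $z_j$ write $\zeta-z_j=\frac12(s_++is_-)^2$. By \eqref{PR}, $r_jPR$ is a smooth positive function of $(s_+^2,s_-^2)$. Let $A_\pm$ be the linear form $C_{d+1}X-C_dY$ with $e^{i\theta_j}$ replaced by $\pm1$. It is smooth near the puncture, and
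\begin{equation*}
G=\frac{|s_+A_+-is_-A_-|^2}{2r_jPR}.
\end{equation*}
This expression is smooth and even in both $s_+$ and $s_-$. Let $\phi_+,\phi_-$ be the coordinates dual to $u_{j-1},u_j$. The behavior on the two adjacent rods then shows that
\begin{equation*}
g=E\sum_{\pm}\left(ds_\pm^2+s_\pm^2d\phi_\pm^2\right)+E_1s_+^4d\phi_+^2+E_2s_+^2s_-^2d\phi_+d\phi_-+E_3s_-^4d\phi_-^2,
\end{equation*}
where $E>0$ and the $E_k$ are smooth functions of $(s_+^2,s_-^2)$. This gives the rest of \eqref{axisbc}, and smoothness at the fixed point when $u_{j-1},u_j$ is a basis of $\Lambda$.

Condition \eqref{inftybc} follows from \eqref{expansion}. Suppose that $\lambda=1$. Then $e^{2\nu}-1$, $\rho^{-1}\im\Phi-1$ and $(\operatorname{Re}\Phi-N\cos\theta)/\sin^2\theta$ are analytic functions of $(r^{-1},\cos\theta)$ that vanish at $r=\infty$. The first two agree on $\Gamma_0$ and $\Gamma_n$. Thus $g$ is asymptotic to \eqref{model} with all derivatives, and in particular it is complete. The manifold is simply connected because the rod vectors generate $\Lambda$.
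\end{proof}

The following result, whose proof is given in Section \ref{param}, shows that no harmonic map has been missed.

\begin{thm}\label{complete}
Fix $\lambda$, $d$ and the punctures. Then $\Theta$ is a homeomorphism from the set of weights, normalized by $h_d=1$ if $\lambda=0$, onto $\mathcal{D}$. The weights $\Theta^{-1}(\vartheta)$ depend continuously on the punctures.
\end{thm}

\begin{cor}\label{all}
Every toric ALF or ALE instanton is one of the metrics of Proposition \ref{solution}, and its rod vectors are $\bv_p=u_p$.
\end{cor}

\begin{proof}
Choose the weights so that $\Theta(w)$ is the sequence of arguments of the $\bv_p$. The two harmonic maps satisfy the same conditions \eqref{axisbc} and \eqref{inftybc}, so they agree. By \eqref{einstein} the two functions $\nu$ differ by a constant. There is no conical singularity along $\Gamma_n$ and $\bv_n=u_n$, so this constant is zero by Lemma \ref{regular}. The absence of conical singularities on the other rods then gives $\bv_p=u_p$.
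\end{proof}

\section{Restrictions on the Rod Structure}\label{restrictions}

For two vectors $v,v'$ we will write
\begin{equation*}
\Pi(v,v')=\{sv+s'v'\mid |s|+|s'|<1\}.
\end{equation*}
When $\lambda=0$, the set $\Pi(u_0,u_n)$ is the open square $|X|,|Y|<1$.

\begin{lem}\label{strict}
Let $0<p<n$. If $1\leq d\leq n-2+\lambda$, then
\begin{equation*}
|X(u_p)|<1,\qquad |F_{p+1}(z_p)|<R(z_p),\qquad |F_{p-1}(z_{p+1})|<R(z_{p+1}),
\end{equation*}
and when $\lambda=0$ we also have $u_p\in\Pi(u_0,u_n)$. If instead $\lambda=0$ and $d\in\{0,n-1\}$, then there is a linear function that takes the values $\pm1$ on all of $u_0,\dots,u_n$, and has the same value on $u_0$ and $u_2$.
\end{lem}

\begin{proof}
For $1\leq l\leq n-1$, the sum $\Sigma_l(\epsilon^p_k)$ has terms of both signs. Together with \eqref{uXY}, this gives the claims on $X(u_p)$ and on $\Pi(u_0,u_n)$.

The terms of $F_{p+1}(z_p)$ are indexed by the sets $S\not\ni p$ of size $d$, and also of size $d-1$ when $\lambda=1$. A term is negative exactly when $p+1\in S$. In the stated range of $d$ both signs occur, so $|F_{p+1}(z_p)|<R(z_p)$. The other inequality is symmetric.

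For the last statement, use the function $X$ if $d=0$. If $d=n-1$ use $Y$, noting that $Y(u_p)=(-1)^{n-p}$.
\end{proof}

\begin{prop}\label{restrict}
Let $(M,g)$ be a toric instanton which is not hyperk\"ahler. Then $1\leq d\leq n-2+\lambda$, and for $0<p<n$
\begin{equation*}
|\kappa_p|\leq1,\qquad |X(\bv_p)|<1.
\end{equation*}
If $n\geq3$, then $\kappa_1=\pm1$. In the ALE case we have in addition $\bv_p\in\Pi(\bv_0,\bv_n)$ and $|H|<n$.
\end{prop}

\begin{proof}
Apply Corollary \ref{all}. If $d=0$, then $g$ is the Gibbons--Hawking metric with potential $\lambda+\sum w_j/r_j$, which is hyperk\"ahler. The case $d=n-1+\lambda$ reduces to this one by reversing the orientation. Hence the first part of Lemma \ref{strict} applies.

The $\delta_j$ are all equal to the covolume of $\Lambda$. Thus \eqref{kappa} and \eqref{det} give
\begin{equation}\label{kappaformula}
\kappa_p=\frac{\det(u_{p-1},u_{p+1})}{\delta_p}=\frac{F_{p+1}(z_p)}{R(z_p)}+\frac{F_{p-1}(z_{p+1})}{R(z_{p+1})}.
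\end{equation}
This is an integer in $(-2,2)$. If $n\geq3$ and $\kappa_1=0$, then $\bv_2=-\bv_0$, contrary to $|X(\bv_2)|<1$. Lastly, in the ALE case $|H|=|\det(u_0,u_n)|/\delta_1$. By \eqref{det} and \eqref{triangle} this is a sum of $n$ terms of modulus at most $1$, and the term with $j=2$ has modulus less than $1$.
\end{proof}

\section{Collision of Punctures}\label{collision}

We now show that a group of colliding punctures, after rescaling, converges to a member of the family with $\lambda=0$.

\begin{prop}\label{collide}
Consider a sequence of punctures and weights with $\lambda=1$ and with $n$, $d$ fixed. Assume that the vectors $u_m$ converge, and that the $\delta_j$ have positive limits. Let $q\geq p+2$, and suppose that for some $\va\to0$ the ratios $\ell_m/\va$ have finite positive limits for $p<m<q$, while $\ell_p/\va$ and $\ell_q/\va$ tend to infinity. Then there is a member of the family with $\lambda=0$ and $q-p$ punctures, whose vectors $\hat u_p,\dots,\hat u_q$ are carried to the limits of $u_p,\dots,u_q$ by an invertible linear map.
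\end{prop}

\begin{proof}
Let $I=\{p+1,\dots,q\}$ index the colliding punctures. Write $R=\sum_eR_e$, where $R_e$ collects the terms of \eqref{PR} with $|S\cap I|=e$. Below, $c$ and $C$ are positive constants that are uniform along the sequence, and we pass to subsequences freely.

\textit{Step 1.} Let $\va\leq\varrho\leq\min\{1,\ell_p,\ell_q/2\}$ and consider the point $y=z_q+\varrho$ of $\Gamma_q$. Take $j,j'\in I$. The distance $|y-z_k|$ is comparable to $\varrho$ for $k\in I$, and to $|z_j-z_k|$ for $k\notin I$. Distances between distinct punctures of $I$ are comparable to $\va$. A termwise comparison therefore yields
\begin{equation*}
R(y)\geq c\left(\frac{\varrho}{\va}\right)^{e'}R_{e'}(z_{j'}).
\end{equation*}
If $S\not\ni j$ indexes a term of $R$, then $S\cup\{j\}$ indexes a term of $P$. The latter is the term of $S$ in $R(z_j)$ multiplied by $w_jr_j^{-1}\prod_{k\in S}|z_j-z_k|/r_k$. Hence
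\begin{equation*}
P(y)\geq c\,\frac{w_j}{\varrho}\left(\frac{\va}{\varrho}\right)^{e}R_e(z_j).
\end{equation*}
On the other hand, \eqref{key} and \eqref{det} give $PR(y)\leq CD^2/\varrho\leq Cw_jR(z_j)^2/\varrho$. It follows that for all $e$ and $e'$,
\begin{equation}\label{concentration}
R_e(z_j)R_{e'}(z_{j'})\leq C\left(\frac{\va}{\varrho}\right)^{e'-e}R(z_j)^2.
\end{equation}

\textit{Step 2.} Take $\varrho=\va$ in \eqref{concentration} and sum over $e$ and $e'$. We find that the numbers $R(z_j)$, $j\in I$, are comparable to each other. By \eqref{det}, so are the weights $w_j$, $j\in I$.

Next choose $\hat d$ such that $R_{\hat d}(z_q)\geq cR(z_q)$. The sets that contribute to $R(z_q)$ omit $q$, so $0\leq\hat d\leq|I|-1$. Take $\varrho$ as large as is allowed, so that $\varrho/\va\to\infty$. For $e\neq\hat d$, apply \eqref{concentration} to $R_{\hat d}(z_q)$ and $R_e(z_j)$, with the smaller index placed first. The result is
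\begin{equation}\label{single}
R_e(z_j)=o(R(z_j))\qquad\text{ for }e\neq\hat d,\ j\in I.
\end{equation}

\textit{Step 3.} Let $j\in I$ and $p\leq m\leq q$. By \eqref{single}, only sets with $|S\cap I|=\hat d$ contribute to $F_m(z_j)$ at leading order. In each factor that joins a puncture of $I$ to one outside of $I$, we may replace the former by $z_q$ with relative error $o(1)$. The punctures outside of $I$ contribute no signs to \eqref{Fp}. The sum therefore factors, and
\begin{equation*}
F_m(z_j)=\Omega\left(F^I_m(z_j)+o(R^I(z_j))\right).
\end{equation*}
Here $\Omega>0$ does not depend on $j$ or $m$, and $F^I_m$, $R^I$ are formed from the punctures and weights of $I$ alone, with $\lambda=0$ and degree $\hat d$.

The rescaled punctures $(z_j-z_q)/\va$ and weights $w_j/w_q$, $j\in I$, converge to distinct points and positive numbers. Let $\hat u_m$ be the vectors of this limit. Formula \eqref{det} now shows that $\lim\det(u_m,u_{m'})$ is a fixed positive multiple of $\det(\hat u_m,\hat u_{m'})$, for all $p\leq m,m'\leq q$. Hence the linear map that takes $\hat u_p,\hat u_{p+1}$ to the limits of $u_p,u_{p+1}$ has the desired property.
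\end{proof}

\section{The Flow of Punctures}\label{flow}

The main result of this section gives conditions under which all conical singularities can be removed.

\begin{thm}\label{balance}
Let $\bv_0,\dots,\bv_n$, $n\geq2$, be vectors in a plane lattice $\Lambda$ such that each consecutive pair is a basis. Let $X$ be a linear function with $|X(\bv_0)|=|X(\bv_n)|=1$. Assume that
\begin{enumerate}
\item[(a)] $|\kappa_p|\leq1$ for $0<p<n$;
\item[(b)] $0<|X(\bv_p)|<1$ for $0<p<n$;
\item[(c)] whenever $q\geq p+2$, some $\bv_m$ with $p<m<q$ lies outside of $\Pi(\bv_p,\bv_q)$.
\end{enumerate}
Then there is a toric ALF instanton with these rod vectors, for which $\partial_t$ spans the kernel of $X$. It is asymptotically flat if and only if $\bv_n=\pm\bv_0$.
\end{thm}

\begin{proof}
Choose signs and a second coordinate $Y$ so that \eqref{normal} holds, and let $\vartheta\in\mathcal{D}$ be the arguments of the $\bv_p$. Place $z_1$ at the origin. For each choice $\ell=(\ell_1,\dots,\ell_{n-1})$ of positive lengths, Theorem \ref{complete} provides weights with $\Theta(w)=\vartheta$. Thus
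\begin{equation*}
u_p=e^{\mathbf{b}_p}\bv_p,\qquad \mathbf{b}_0=\mathbf{b}_n=0,
\end{equation*}
for continuous functions $\mathbf{b}_p(\ell)$. By Lemma \ref{regular} the cone angle along $\Gamma_p$ is $2\pi e^{-\mathbf{b}_p}$, so that $\mathbf{b}_p$ is the logarithmic angle defect. The same lemma shows that it is enough to find a stagnation point of the flow $\dot\ell_p=-\mathbf{b}_p(\ell)$.

We first exclude scattering. By \eqref{triangle} and (b) we have $e^{\mathbf{b}_p}\leq1/|X(\bv_p)|$. Hence the $\delta_j$ are bounded above independently of $\ell$. Evaluating \eqref{key} at the midpoint of $\Gamma_p$ gives
\begin{equation*}
e^{2\mathbf{b}_p}X(\bv_p)^2=X(u_p)^2\geq1-\frac{1}{\ell_p}\sum_{j=1}^n\delta_j.
\end{equation*}
Since $|X(\bv_p)|<1$, there is a number $\ell_*$ such that $\mathbf{b}_p>0$ whenever $\ell_p\geq\ell_*$, regardless of the other lengths.

Now confine the flow to the cube $[\va,\ell_*]^{n-1}$. By Brouwer's theorem, the self-map of the cube given by
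\begin{equation*}
\ell_p\mapsto\min\big\{\ell_*,\max\{\va,\ell_p-\mathbf{b}_p(\ell)\}\big\}
\end{equation*}
has a fixed point. No length is equal to $\ell_*$ at this point, and so
\begin{equation}\label{stagnate}
\mathbf{b}_p=0\ \text{ if }\ell_p>\va,\qquad \mathbf{b}_p\geq0\ \text{ if }\ell_p=\va.
\end{equation}
The proof is complete if, for some $\va$, all lengths exceed $\va$.

Suppose not, and let $\va\to0$. Along a subsequence each $\ell_m/\va$ converges in $[1,\infty]$, with at least one finite limit. The $\mathbf{b}_m$ are nonnegative and bounded above, so we may assume that they converge too. Choose a maximal block $p<m<q$ on which the limits of $\ell_m/\va$ are finite. Then $\mathbf{b}_p=\mathbf{b}_q=0$ by \eqref{stagnate}, and Proposition \ref{collide} applies. From here on $u_m$ and $\mathbf{b}_m$ denote the limits, and $\hat d$ is the degree of the limiting configuration.

If $1\leq\hat d\leq q-p-2$, then Lemma \ref{strict} gives $u_m\in\Pi(\bv_p,\bv_q)$ for all $p<m<q$. Since $\mathbf{b}_m\geq0$, the same is true of $\bv_m$, which contradicts (c). Otherwise, Lemma \ref{strict} gives a linear function equal to $1$ on $u_p$ and $u_{p+2}$, and to $\pm1$ on $u_{p+1}$. Applying it to $\bv_p+\bv_{p+2}=\kappa_{p+1}\bv_{p+1}$ produces
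\begin{equation*}
1+e^{-\mathbf{b}_{p+2}}=|\kappa_{p+1}|\,e^{-\mathbf{b}_{p+1}}\leq|\kappa_{p+1}|,
\end{equation*}
which contradicts (a). Thus no collision occurs.
\end{proof}

Condition (c) holds automatically for a pair with $|\det(\bv_p,\bv_q)|\leq2$, where determinants are measured in $\Lambda=\Z^2$. Indeed, if the determinant is $1$ or $2$, then $\Pi(\bv_p,\bv_q)$ contains no nonzero lattice point. If it is $0$, then $\bv_{p+1}$ is not in the span of $\bv_p$ and $\bv_q$. We will use the vectors
\begin{equation}\label{letters}
\be_0=(1,-1),\qquad\be_1=(1,0),\qquad\be_2=(0,1),\qquad\be_3=(1,1).
\end{equation}
Any two of them form a basis, apart from the pair $\be_0,\be_3$, which has determinant $2$.

\begin{cor}\label{alf}
For each $k\geq3$ there is a toric ALF instanton with $b_2=k$ and with end $\R_+\times L(3,1)$, which is not hyperk\"ahler.
\end{cor}

\begin{proof}
Up to signs, take the sequence $\be_0,\be_2,\be_1,\be_3,\be_1,\be_3,\dots,(2,1)$ with $k+2$ terms, and let $X(s,s')=(2s-s')/3$. Conditions (a) and (b) are immediate. The only pair with determinant greater than $2$ consists of the two ends, and $\be_2=\frac13(2,1)-\frac23\be_0$ verifies (c) for this pair. Since $\kappa_1$ is odd, the manifold is not spin, and so it is not hyperk\"ahler.
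\end{proof}

\section{Proof of the Main Theorems}\label{proofs}

Let $M$ have a rod structure with $\bv_n=\pm\bv_0$. Then $\vartheta_n-\vartheta_0=d\pi$ with $0<d<n$. Joining $\Gamma_0$ to $\Gamma_n$ exhibits $M$ as the complement of a circle in a closed, simply connected $T^2$-manifold $\hat M$ with $n$ fixed points. Embedded circles in $\hat M$ are all isotopic, so $\hat M$ determines $M$.

The signature of $\hat M$ is the sum, over the fixed points of a generic circle subgroup, of the sign of the product of the two weights \cite{AH}. With a suitable orientation, this sign is positive at $z_j$ exactly when the segment from $\bv_{j-1}$ to $\bv_j$ crosses the Lie algebra of the subgroup. That happens $d$ times, so the signature is $2d-n$, and
\begin{equation}\label{ab}
a:=b^+(\hat M)=d-1,\qquad b:=b^-(\hat M)=n-d-1.
\end{equation}
By Orlik--Raymond \cite{OR}, $\hat M$ is $S^4$ or a connected sum of copies of $\CP$, $\CPb$ and $S^2\times S^2$. Recall that $(S^2\times S^2)\#\CP\cong2\CP\#\CPb$. It follows that $\hat M\cong a\CP\#b\CPb$ if $n=2$, or if some $\kappa_p$ is odd.

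\subsection{Necessity}
Let $(M,g)$ be an AF toric instanton. The function $X$ takes the values $\pm1$ on $\bv_0$ and $\bv_n$, and $0<d<n$. Hence the conclusions of Proposition \ref{restrict} hold, since its proof uses only this range of $d$. In particular $\hat M\cong a\CP\#b\CPb$. If $n=3$, then $\hat M$ is $\CP$ up to orientation.

Assume that $n\neq3$. From \eqref{kappa} and $|\kappa_p|\leq1$ we obtain
\begin{equation*}
\frac{\det(\bv_p,\bv_{p+3})}{\det(\bv_p,\bv_{p+1})}=\kappa_{p+1}\kappa_{p+2}-1\leq0,
\end{equation*}
and therefore $\vartheta_{p+3}-\vartheta_p\geq\pi$. Suppose that $n\geq3d$. Since $\vartheta_n-\vartheta_0=d\pi$, this forces $n=3d$ and $\vartheta_3-\vartheta_0=\pi$. Then $\bv_3=-\bv_0$ with $3<n$, contrary to $|X(\bv_3)|<1$. Thus $n\leq3d-1$, which by \eqref{ab} is the inequality $b\leq2a$. Reversing the orientation gives $a\leq2b$.

\subsection{Existence}
Take $X$ with $X(\be_1)=\frac13$ and $X(\be_2)=-\frac23$, so that $X(\be_0)=1$ and $X(\be_3)=-\frac13$. Consider sequences
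\begin{equation*}
\be_0,\ \mathbf{w},\ \be_0,
\end{equation*}
where $\mathbf{w}$ is a word in $\be_1,\be_2,\be_3$ with no two adjacent letters equal, and with $\be_3$ absent from the first two and the last two places. After signs are adjusted, each such sequence satisfies (a), (b) and (c). By Theorem \ref{balance} it is the rod structure of an AF instanton.

The words $\be_1$ and $\be_1\be_2$ give $\hat M=S^4$ and $\hat M=\CP$. For longer words $\kappa_1$ is odd, so it remains to realize every nonzero pair $(a,b)$ with $a\leq2b$ and $b\leq2a$. These pairs are precisely the nonempty sums of the pairs $(1,1)$, $(1,2)$ and $(2,1)$. For instance, if $a\leq b$ then $(a,b)=(b-a)(1,2)+(2a-b)(1,1)$.

The number $d\pi$ is the sum of the counterclockwise angles from each line $\R\bv_{j-1}$ to the next. A loop through two lines contributes $2$ to $n$ and $1$ to $d$. A loop through three lines contributes $3$ to $n$, and $1$ or $2$ to $d$ according to its direction. By \eqref{ab}, the words
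\begin{equation*}
\be_1\be_2\be_1,\qquad\be_1\be_2\be_1\be_2,\qquad\be_2\be_1\be_2\be_1
\end{equation*}
therefore realize the three generating pairs. At the second letter of any of these words we may insert any number of loops through two or three of the letters $\be_1,\be_2,\be_3$. This preserves the first two and the last two letters, and each loop adds a generating pair of our choice to $(a,b)$. This completes the proof of Theorem \ref{main}.

\subsection{Rigidity}
We now prove Theorem \ref{second}. The bound on self-intersections is contained in Proposition \ref{restrict}, and the count of rod structures follows from it. In the ALF case, replacing $(z_j,w_j)$ by $(sz_j,s^{1-2d}w_j)$ multiplies $\Phi$ by $s$ and rescales the metric. Thus for $n=2$ and $d=1$, the metric is determined up to scale by $w_1\ell_1$ and $w_2\ell_1$.

If $M$ is spin, then all $\kappa_p$ are even. Proposition \ref{restrict} then gives $n=2$, $\lambda=1$, $d=1$ and $\kappa_1=0$. Hence $N=0$, which by \eqref{N} means that $w_1w_2\ell_1^2=1$. The remaining parameter is determined by
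\begin{equation*}
X(\bv_1)=\frac{w_1-w_2}{w_1+w_2}\in(-1,1).
\end{equation*}
For a Kerr metric this number is, up to sign, the ratio of angular velocity to surface gravity, and it takes every value in $(-1,1)$. This proves (1).

Under the hypothesis of (2), a primitive multiple of $\partial_t$ forms a basis of $\Lambda$ together with $\bv_n$. Then $X$ is integer valued on $\Lambda$, and so $X(\bv_p)=0$ for $0<p<n$. Consecutive rod vectors are independent, so $n=2$, $d=1$ and $w_1=w_2$. By \eqref{kappaformula},
\begin{equation*}
\kappa_1=2\,\frac{1-w_1\ell_1}{1+w_1\ell_1}.
\end{equation*}
Hence there is one metric up to scale for each $\kappa_1\in\{0,\pm1\}$. The Schwarzschild metric and the two orientations of the Taub-bolt metric account for all three.

In the ALE case $n\geq3$, so $\kappa_1=\pm1$. Write $\bv_1=(s\bv_0\pm\bv_n)/|H|$, where $s$ is prime to $|H|$. Then $H$ is generated by the rotation with angles $2\pi(s,\pm1)/|H|$. Both $\bv_1$ and $\bv_2=\kappa_1\bv_1-\bv_0$ lie in $\Pi(\bv_0,\bv_n)$, and this gives $2\leq|s|\leq|H|-2$. Therefore $|H|\geq5$ and $s\not\equiv\pm1$ modulo $|H|$, so that $H$ is not conjugate to a subgroup of $SU(2)$. Together with $|H|<n=\chi(M)$, this proves (3).

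\section{Parameterization of the Singular Harmonic Maps}\label{param}

This section contains the proof of Theorem \ref{complete}. The set of normalized weights and the set $\mathcal{D}$ are connected manifolds of dimension $n-1+\lambda$, and $\Theta$ is continuous. We will show that $\Theta$ is injective and proper.

\begin{lem}\label{injective}
The map $\Theta$ is injective.
\end{lem}

\begin{proof}
By Lemma \ref{regular} and Section \ref{background}, $\Theta(w)$ determines $\Phi$. It is therefore enough to recover the weights from $\Phi$. We use the monic polynomial $\psi=F/C_d$ and the function $V=\im\Phi/\rho$. On $\Gamma_n$, the polynomial $\psi$ is equal to $\psi_0=Q_d+\lambda Q_{d-1}/h_{d-1}$, which has $d$ simple real zeros \cite{Szego}. Moreover, by \eqref{V},
\begin{equation*}
V=\lambda+\sum_j\frac{w_j\psi_0(z_j)^2}{z-z_j}\qquad\text{ on }\Gamma_n.
\end{equation*}
Thus $\Phi$ determines the numbers $w_j\psi_0(z_j)^2$. This suffices if $d=0$.

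Let $d\geq1$, and write $\psi=\psi_0+i\rho\psi_1+O(\rho^2)$ near a point $z\in\Gamma_n$. Expanding $B(\psi,f)=0$ to first order in $\rho$ and using \eqref{repro}, we find that for $f\in\cP_{d-1}$
\begin{equation*}
\int\psi_1f\,d\mu=-\sum_j\frac{w_j\psi_0(z_j)f(z_j)}{z-z_j}=-\frac{V}{\psi_0(z)}f(z).
\end{equation*}
Hence $\psi_1=-VK(z,\cdot)/\psi_0(z)$, where $K$ is the reproducing kernel of $\cP_{d-1}$ in $L^2(\mu)$. By \eqref{firstderiv},
\begin{equation*}
\frac{2\Phi_\zeta}{V}=\frac{\psi(\zeta)}{\bar\psi(\zeta)}=1-2i\rho V\frac{K(z,z)}{\psi_0(z)^2}+O(\rho^2).
\end{equation*}
So $\Phi$ determines the rational function $K(z,z)/\psi_0(z)^2$. The numerator is positive on the real line, and therefore both $\psi_0$ and $K(z,z)$ are determined. We now know $w_j$ whenever $\psi_0(z_j)\neq0$.

If $\psi_0(z_j)=0$, let $f=\psi_0/(x-z_j)$. It is orthogonal to $(x-z_j)\cP_{d-2}$, so it is a multiple of $K(z_j,\cdot)$. Consequently $\int f\,d\mu=f(z_j)/K(z_j,z_j)$. This identity involves only $w_j$ and the weights that are already known, and $f(z_j)\neq0$. It determines $w_j$.
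\end{proof}

\begin{lem}\label{proper}
Consider a sequence of punctures that converge to distinct points, together with normalized weights for which $\Theta(w)$ converges in $\mathcal{D}$. Then the weights are bounded away from $0$ and $\infty$.
\end{lem}

\begin{proof}
Testing \eqref{h} with $(x-z_1)Q_{d-1}$ gives $h_d\leq(z_n-z_1)^2h_{d-1}$. Since $N=\tan\vartheta_n$ is bounded, it follows from \eqref{N} that $h_d$ and $1/h_{d-1}$ are bounded.

Pass to a subsequence along which each weight converges in $[0,\infty]$. Let $I$ be the set of indices with limit $\infty$, and $J$ the set with finite positive limit. By \eqref{h}, the bound on $h_d$ gives $|I|\leq d$. The bound on $1/h_{d-1}$ gives $|I|+|J|\geq d$, and when $\lambda=0$ the condition $h_d=1$ gives $|I|+|J|\geq d+1$. Thus $d'=d-|I|$ satisfies $0\leq d'\leq|J|-1+\lambda$.

Put $\varpi=\prod_{k\in I}(x-z_k)$. On $\Gamma_p$, the determinants $C_d$ and $C_{d+1}$ are affine in each weight. Divided by $\Delta_I^2\prod_{k\in I}\epsilon^p_kw_k$, they converge to the determinants of the limiting form on $\varpi\cP_{d'-1}$ and $\varpi\cP_{d'}$. After the factor $\varpi$ is removed, this is the form \eqref{B} of degree $d'$, for the punctures of $J$ with weights $w_j\varpi(z_j)^2$, plus a multiple of $[x^{2d'}](f_1f_2)$ that does not depend on $p$. The extra term acts as a shear. The normalizing shear from \eqref{expansion} is bounded, since the zeros of $Q_d$ lie in $[z_1,z_n]$.

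We conclude that the lines $\R u_p$ converge to those of the reduced configuration, up to a common shear. Here we use that the vectors of the reduced configuration are nonzero, by \eqref{det} or because $J$ is empty and $C_0=1$. If some $j$ were not in $J$, then $\R u_{j-1}$ and $\R u_j$ would have the same limit. This is impossible because $\Theta(w)$ converges in $\mathcal{D}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
By Lemma \ref{injective} and invariance of domain, $\Theta$ is a homeomorphism onto an open subset of $\mathcal{D}$. The image is closed by Lemma \ref{proper}, so it is all of $\mathcal{D}$. If the punctures converge to distinct points, then by Lemma \ref{proper} the weights $\Theta^{-1}(\vartheta)$ stay in a compact set. By Lemma \ref{injective} they have only one limit point, which gives the continuous dependence.
\end{proof}

\appendix

\section{Verification of the Field Equations}

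\begin{proof}[Proof of Proposition \ref{solution}]
For a rational function $f(x)$ with no real poles, define
\begin{equation*}
L(f)=\sum_j\frac{w_jf(z_j)}{r_j}+\lambda[x^{2d-1}]\frac{f(x)}{\sqrt{(x-\zeta)(x-\bar\zeta)}},
\end{equation*}
where the last expression is expanded at $x=+\infty$. Let $\bar f$ denote $f$ with conjugated coefficients. Then $L(\bar f)=\overline{L(f)}$, and $L(f\bar f)$ is positive definite on $\cP_d$. We also have
\begin{equation*}
B(f_1,f_2)=L\big((\zeta-x)f_1f_2\big),\qquad
\partial_\zeta L(f)=L\Big(\partial_\zeta f+\frac{f}{2(x-\zeta)}\Big),
\end{equation*}
and similarly for $\partial_{\bar\zeta}$. In the monomial bases, $P$ is the determinant of $L(f_1\bar f_2)$ on $\cP_d$, and $R$ is the determinant of $L((x-\zeta)(x-\bar\zeta)f_1\bar f_2)$ on $\cP_{d-1}$.

The matrix of $B$ has positive definite imaginary part, so $C_d\neq0$. The monic polynomial $\psi=F/C_d$ satisfies $B(\psi,\cP_{d-1})=0$, and $\Phi=B(\psi,\psi)=B(\psi,\bar\psi)$. Hence $\im\Phi=\rho V$, where
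\begin{equation}\label{V}
V=L(\psi\bar\psi)=\lambda+\sum_j\frac{w_j|\psi(z_j)|^2}{r_j}>0.
\end{equation}
Set $\tilde L(f)=L\big(\frac{\zeta-x}{x-\bar\zeta}f\big)$. Dividing $f\in\cP_d$ by $x-\zeta$ or by $x-\bar\zeta$, and using orthogonality, we obtain
\begin{equation}\label{repro}
L(\psi f)=f(\zeta)L(\psi)=\frac{Vf(\zeta)}{\bar\psi(\zeta)},\qquad\tilde L(\psi f)=f(\bar\zeta)\tilde L(\psi).
\end{equation}
Note that $\bar\psi(\zeta)L(\psi)=V$, so $\bar\psi(\zeta)$ and $\psi(\bar\zeta)$ are nonzero. The derivatives of $\psi$ lie in $\cP_{d-1}$, and they do not contribute to those of $\Phi=B(\psi,\psi)$. Therefore
\begin{equation}\label{firstderiv}
2\Phi_\zeta=L(\psi^2)=\frac{V\psi(\zeta)}{\bar\psi(\zeta)},\qquad2\Phi_{\bar\zeta}=\tilde L(\psi^2)=\psi(\bar\zeta)\tilde L(\psi).
\end{equation}

For $f\in\cP_{d-1}$, differentiating $B(\psi,f)=0$ and conjugating \eqref{repro} give, respectively,
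\begin{equation*}
B(\psi_{\bar\zeta},f)=-\frac{\Phi_{\bar\zeta}f(\bar\zeta)}{\psi(\bar\zeta)},\qquad
B(\bar\psi-\psi,f)=2i\rho L(\bar\psi f)=\frac{2i\rho Vf(\bar\zeta)}{\psi(\bar\zeta)}.
\end{equation*}
Since $B$ is nondegenerate on $\cP_{d-1}$, it follows that $\psi_{\bar\zeta}=\Phi_{\bar\zeta}(\psi-\bar\psi)/(2i\rho V)$. Using $\frac{2i\rho}{x-\bar\zeta}=1+\frac{\zeta-x}{x-\bar\zeta}$, we then compute
\begin{equation*}
\Phi_{\zeta\bar\zeta}=L(\psi\psi_{\bar\zeta})+\frac14L\Big(\frac{\psi^2}{x-\bar\zeta}\Big)
=\frac{\Phi_{\bar\zeta}(2\Phi_\zeta-V)}{2i\rho V}+\frac{\Phi_\zeta+\Phi_{\bar\zeta}}{4i\rho}.
\end{equation*}
This is the first equation of \eqref{einstein}.

With respect to $L(f_1\bar f_2)$, the space $\cP_d$ is the orthogonal sum of $(x-\zeta)\cP_{d-1}$ and the line spanned by $\bar\psi$. Taking determinants gives $P|\bar\psi(\zeta)|^2=RV$. Also $C_d\psi(\bar\zeta)=F(\bar\zeta)=R$. Hence $PR=V|C_d|^2$, and \eqref{GW} follows from \eqref{V}.

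Finally, let $f_0=\bar\psi/\sqrt V$, and let $f_1,\dots,f_d$ be an orthonormal basis of $(x-\zeta)\cP_{d-1}$. Differentiating the two Gram determinants yields
\begin{equation*}
\partial_\zeta\ln P=\frac12\sum_{k=0}^dL\Big(\frac{f_k\bar f_k}{x-\zeta}\Big),\qquad
\partial_\zeta\ln R=-\frac12\sum_{k=1}^dL\Big(\frac{f_k\bar f_k}{x-\zeta}\Big).
\end{equation*}
Thus $2\nu_\zeta=\frac{1}{2V}L\big(\frac{\psi\bar\psi}{x-\zeta}\big)$. On the other hand, the conjugate of the second identity in \eqref{repro}, together with \eqref{firstderiv}, shows that
\begin{equation*}
-V-2i\rho L\Big(\frac{\psi\bar\psi}{x-\zeta}\Big)=L\Big(\frac{\bar\zeta-x}{x-\zeta}\,\bar\psi\psi\Big)
=\frac{2\bar\Phi_\zeta\,\psi(\zeta)}{\bar\psi(\zeta)}=\frac{4\Phi_\zeta\bar\Phi_\zeta}{V}.
\end{equation*}
Combining the last two formulas gives the second equation of \eqref{einstein}.
\end{proof}

\end{document}
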